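\documentclass[10pt,a4paper,fleqn]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm,mathrsfs,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathscr{X}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\dn}{\partial_{\mathbf n}}

\begin{document}

\begin{center}
{\bf\large The total cross-section determines a connected planar obstacle}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the total scattering cross-section of a sound-soft continuum $K$ in the plane, as a function of frequency and incident direction, determines $K$ up to translation and the reflection $x\mapsto -x$. No regularity, convexity, symmetry or genericity is required. Uniqueness holds among all nonpolar compact sets, modulo holes and polar sets. There is a parallel result for sound-hard Lipschitz obstacles. As an application, $K$ is determined by the expected areas of the Wiener sausages that it sweeps out along Brownian bridges.
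\end{abstract}

\section{Introduction}

Let $K$ be a nonpolar compact set in $\R^2=\C$, and let $Y$ be the unbounded component of its complement. A plane wave with frequency $\lambda>0$ and direction $\omega\in S^1$ generates a total wave $u$. This solves $(\Delta+\lambda^2)u=0$ in $Y$, satisfies the Dirichlet condition $\chi u\in H^1_0(Y)$ for all $\chi\in C_0^\infty(\R^2)$, and differs from the plane wave by an outgoing wave:
\[
u(x)=e^{i\lambda\omega\cdot x}+|x|^{-1/2}e^{i\lambda|x|}\left\{u_\infty(x/|x|)+o(1)\right\}.
\]
The total cross-section is
\[
\sigma_K(\lambda,\omega):=\int_{S^1}|u_\infty(\theta)|^2\,d\theta .
\]
It measures the power removed from the beam, and records neither the phase nor the angular distribution of the scattered wave.

Write $K\approx K'$ if the corresponding domains $Y$ and $Y'$ differ by a polar set. The cross-section is unchanged under this equivalence and under translations. By reciprocity it is also unchanged when $K$ is replaced by $-K$. We show that a continuum (a compact connected set with more than one point) admits no further ambiguity. Throughout, $I\subseteq(0,\infty)$ is a set with a limit point in $(0,\infty)$, and $\Omega\subseteq S^1$ is an infinite set.

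\begin{theorem}\label{soft}
Let $K$ be a continuum and $K'$ any nonpolar compact set in the plane. Then $\sigma_K=\sigma_{K'}$ on $I\times\Omega$ if and only if $K'\approx a+K$ or $K'\approx a-K$ for some $a\in\R^2$.
\end{theorem}

The proof is constructive. It recovers the Laurent coefficients of the Riemann map onto $Y$ one at a time, by solving linear equations and extracting a single square root. The method also handles the Neumann (sound-hard) condition.

\begin{theorem}\label{hard}
Let $K$ and $K'$ be compact sets, each bounded by a Lipschitz Jordan curve and each either sound-soft or sound-hard. Suppose their total cross-sections agree on $I\times\Omega$. Then the boundary conditions coincide, and $K'=a+K$ or $K'=a-K$ for some $a\in\R^2$.
\end{theorem}

For a smooth strictly convex obstacle, $\sigma_K$ tends to twice the width of the shadow as $\lambda\to\infty$ \cite{MT}, and there is a full asymptotic expansion \cite{Mel}. The limit cannot distinguish a disc from another body of the same constant width. Cross-section data for starlike obstacles in odd dimensions are considered in \cite{Chen}. We know of no earlier uniqueness theorem for the total cross-section that goes beyond convex or starlike obstacles. For the related data given by the scattering phase, isophasal classes are compact \cite{HZ}, and uniqueness is known in a class of symmetric analytic obstacles \cite{Z}.

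Our starting point is the low-energy analysis of McGillivray \cite{McG}, later sharpened to convergent series by Christiansen and Datchev \cite{CD}. It was motivated by a question about Brownian motion. Let $X$ be Brownian motion with generator $\Delta$. Let $\gamma_K(t,x)$ be the expected area of the sausage $\bigcup_{0\le u\le t}(X_u+K)$ when $X$ is pinned at $X_0=0$ and $X_t=x$. The expansion of $\gamma_K(t,0)/t$ in powers of $1/\log t$ was conjectured in \cite{BB} and established in \cite{McG}. Like the corresponding expansion for the free path \cite{Sp,LG}, it depends on $K$ only through its capacity. Sausages of discs and balls with distinct endpoints or with drift are treated in \cite{U,HM}. Define the growth rate under a drift $2v$ by
\[
G_K(v):=\lim_{t\to\infty}\frac1t\,\mathbb{E}_0\Big|\bigcup_{0\le u\le t}(X_u+2uv+K)\Big| .
\]
Once the loop is allowed to open, the whole shape of $K$ becomes visible.

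\begin{theorem}\label{sausage}
Let $K$ be a continuum and $K'$ any nonpolar compact set in the plane. Assume one of the following:
\begin{itemize}
\item[{\it (i)}] $G_K=G_{K'}$ on a nonempty open subset of $\R^2$;
\item[{\it (ii)}] $\gamma_K(t,\cdot)=\gamma_{K'}(t,\cdot)$ for an unbounded set of times $t$.
\end{itemize}
Then $K'\approx a+K$ or $K'\approx a-K$ for some $a\in\R^2$.
\end{theorem}

One may compare this with Matheron's covariogram problem, where the data are the areas $|K\cup(x+K)|$ and the trivial ambiguities are the same. Those data determine planar convex bodies \cite{AB}, but they do not determine all polyominoes \cite{GGZ}.

We do not know whether Theorem \ref{soft} holds when $K$ is disconnected, and we do not decide whether closed loops alone determine a continuum. For arbitrary compact sets we prove the following.

\begin{theorem}\label{rigid}
\begin{itemize}
\item[{\it (i)}] Let $K$ be nonpolar and compact. If $\sigma_K(\lambda,\cdot)$ is constant for each $\lambda\in I$, then $K$ is equivalent to a disc.
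\item[{\it (ii)}] Let $K^\tau$ $(0\le\tau\le1)$ be nonpolar compact subsets of a fixed disc, whose equilibrium measures depend weakly continuously on $\tau$. If their cross-sections agree on $I\times\Omega$, then each $K^\tau$ is equivalent to a translate of $K^0$.
\end{itemize}
\end{theorem}

In Section 2 we recover the forward scattering amplitude from the cross-section. This uses the relation between the sheets of the logarithmic Riemann surface, which was exploited for resonances in \cite{CH,Chr}. Section 3 contains the potential theory. In particular, the equality case of Suita's inequality provides a test for connectedness.

Section 4 shows that each angular harmonic of the forward amplitude carries two leading coefficients at low energy. They are translation-invariant contractions of the polarisation tensors of $K$. The uncontracted tensors are known to determine the Riemann map \cite{KLL}, but the contractions are even in $K$ and lead to a phase retrieval problem. We solve it in Section 5. Theorems \ref{soft} and \ref{rigid} are proved in Section 6, Theorem \ref{hard} in Section 7, and Theorem \ref{sausage} in Section 8.

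\section{The forward amplitude}

{\em Sources.} Only $Y$ enters the scattering problem, so we replace $K$ by $\R^2\setminus Y$. Pairings $\langle\cdot,\cdot\rangle$ are bilinear. Put
\[
\X:=\{\nu\in H^{-1}(\R^2):\ \mathrm{supp}\,\nu\subseteq K\}.
\]
This is the annihilator of $H^1_0(Y)$, so its dual is $\X'=H^1(\R^2)/H^1_0(Y)$. Each $\varphi\in H^1_{\rm loc}$ defines an element of $\X'$. That element is zero exactly when the quasi-continuous version of $\varphi$ vanishes quasi-everywhere on $K$ (\cite{AH} Theorem 9.1.3). Equivalent sets therefore have the same space $\X$.

Let $\Lambda$ be the Riemann surface of the logarithm. For $\kappa\in\Lambda$ set
\[
\zeta:=\kappa^2/4,\qquad \eta:=-\log(\kappa/2)-\gamma,
\]
where $\gamma$ is Euler's constant. The Green kernel of $-\Delta+\kappa^2$ is
\begin{equation}\label{kernel}
g_\kappa(x)=\frac1{2\pi}\sum_{l\ge0}(h_l-\log|x|)\frac{\zeta^l|x|^{2l}}{(l!)^2}
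+\frac{\eta}{2\pi}\sum_{l\ge0}\frac{\zeta^l|x|^{2l}}{(l!)^2},
\end{equation}
with $h_0=0$ and $h_l=1+\dots+1/l$. We also write $g_0(x):=-(2\pi)^{-1}\log|x|$. Convolution with $g_\kappa$ defines a symmetric operator
\[
V(\kappa)=A(\zeta)+\eta\,J(\zeta):\ \X\to\X',
\]
whose two terms correspond to those of (\ref{kernel}). Put $L(\eta):=A(0)+\eta J(0)$.

\begin{lemma}\label{fredholm}
\begin{itemize}
\item[{\it (i)}] $A$ and $J$ are entire in $\zeta$. The operator $V(\kappa)$ is Fredholm of index zero, and $V(\kappa)^{-1}$ is meromorphic on $\Lambda$ with no pole at $\kappa>0$.
\item[{\it (ii)}] $\langle L(\eta)\nu,\bar\nu\rangle\ge\frac12\|\nu\|_{H^{-1}}^2$ for all sufficiently large real $\eta$.
\end{itemize}
\end{lemma}

\begin{proof}
Convolution with $g_0$ maps $\X$ boundedly into $H^1_{\rm loc}$. For $l\ge1$, the kernels $|x|^{2l}$ and $|x|^{2l}\log|x|$, cut off outside a large disc, have $W^{3,1}$-norm at most $C^l$. They map $\X$ into $H^2_{\rm loc}$ with a similar bound. Hence $A$ and $J$ are entire, and $V(\kappa)-V(1)$ is compact. For $\kappa>0$,
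\[
\langle V(\kappa)\nu,\bar\nu\rangle=\int_{\R^2}\frac{|\hat\nu(\xi)|^2}{|\xi|^2+\kappa^2}\,d\xi ,
\]
so $V(\kappa)$ is coercive. The analytic Fredholm theorem gives {\it (i)}. For $0<\kappa\le1$ the integral is at least $\|\nu\|^2_{H^{-1}}$. Since $V(\kappa)-L(\eta)=O(\zeta\eta)$, we obtain {\it (ii)}.
\end{proof}

Define the forward amplitude by
\[
f(\kappa,\omega):=\langle V(\kappa)^{-1}e^{\kappa\omega\cdot x},\,e^{-\kappa\omega\cdot x}\rangle .
\]
It is meromorphic in $\kappa$, and it is even in $\omega$ because $V$ is symmetric. For $v\in\R^2\setminus\{0\}$ put $e_v(x):=e^{v\cdot x}$ and
\[
F(v)=F_K(v):=f(|v|,v/|v|)=\langle V(|v|)^{-1}e_v,e_{-v}\rangle .
\]
This function is real analytic.

\medskip

\noindent{\em Real frequencies.} Fix $\lambda>0$ and $\omega\in S^1$, and write $e:=e^{i\lambda\omega\cdot x}$. Consider the points $\kappa_n:=\lambda e^{-i\pi(n+1/2)}$ of $\Lambda$, for $n\in\mathbb{Z}$. They all have $\zeta=-\lambda^2/4$, and
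\begin{equation}\label{sheets}
f(\kappa_n,\omega)=\big\langle\big(B+i\pi(n+\tfrac12)J\big)^{-1}e,\,\bar e\big\rangle .
\end{equation}
Here $J=J(\zeta)$ and $B=A(\zeta)-(\log(\lambda/2)+\gamma)J$ are real and symmetric. The kernel of $J$ is $(2\pi)^{-2}\int_{S^1}e^{i\lambda\theta\cdot x}d\theta$, so
\begin{equation}\label{J}
\langle J\nu,\bar\nu\rangle=(2\pi)^{-2}\int_{S^1}|\langle\nu,e^{-i\lambda\theta\cdot x}\rangle|^2\,d\theta\ \ge0 .
\end{equation}
The next lemma is the optical theorem.

\begin{lemma}\label{optical}
$V(\kappa_0)$ is invertible, and $f(\kappa_{-1},\omega)-f(\kappa_0,\omega)=2i\lambda\,\sigma_K(\lambda,\omega)$.
\end{lemma}

\begin{proof}
The kernel $g_{\kappa_0}$ is the outgoing one. The far field of $g_{\kappa_0}*\nu$ has modulus $(8\pi\lambda)^{-1/2}|\langle\nu,e^{-i\lambda\theta\cdot x}\rangle|$. Suppose $V(\kappa_0)\nu=0$. Taking imaginary parts gives $\langle J\nu,\bar\nu\rangle=0$, so the far field vanishes. By Rellich's lemma $g_{\kappa_0}*\nu=0$ in $Y$. This function also vanishes almost everywhere on $K$. Hence $\nu=0$, and $V(\kappa_0)$ is invertible.

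The total wave is $e-g_{\kappa_0}*\nu$ with $\nu=V(\kappa_0)^{-1}e$. By (\ref{J}),
\[
\lambda\sigma_K=\tfrac\pi2\langle J\nu,\bar\nu\rangle
=\mathrm{Im}\,\langle V(\kappa_0)\nu,\bar\nu\rangle
=\mathrm{Im}\,\langle e,\bar\nu\rangle=-\mathrm{Im}\,f(\kappa_0,\omega).
\]
By (\ref{sheets}), $f(\kappa_{-1},\omega)$ is the complex conjugate of $f(\kappa_0,\omega)$.
\end{proof}

Translation of $K$ does not change $f$, and reflection replaces $\omega$ by $-\omega$. The lemma therefore proves the ``if'' part of Theorem \ref{soft}.

\begin{lemma}\label{decay}
Suppose that $C:=\epsilon B+tJ$ is coercive for some sign $\epsilon$ and some real $t$. Then no $\kappa_n$ is a pole, and $f(\kappa_n,\omega)\to0$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Equip $\X$ with the inner product $(\nu,\nu'):=\langle C\nu,\overline{\nu'}\rangle$. Then $T:=C^{-1}J$ is bounded, self-adjoint and non-negative. For real $\tau\ne0$ we have $B+i\tau J=\epsilon C\,(1+(i\epsilon\tau-t)T)$, which is invertible. With $y:=C^{-1}e$,
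\[
\langle(B+i\tau J)^{-1}e,\bar e\rangle=\epsilon\,\big((1+(i\epsilon\tau-t)T)^{-1}y,\,y\big).
\]
If $T\nu=0$, then $(\nu,y)=\langle\nu,\bar e\rangle=0$ by (\ref{J}). So the spectral measure of $y$ has no atom at $0$. The function $x\mapsto(1+(i\epsilon\tau-t)x)^{-1}$ is bounded by $(1+t^2/\tau^2)^{1/2}$ on $[0,\infty)$, and tends to zero for $x>0$ as $\tau\to\infty$. Apply dominated convergence.
\end{proof}

\begin{proposition}\label{recover}
If $\sigma_K=\sigma_{K'}$ on $I\times\Omega$, then $F_K=F_{K'}$.
\end{proposition}

\begin{proof}
Fix $\omega\in\Omega$, and let $D(\kappa)$ be the difference of the two forward amplitudes. By Lemma \ref{optical}, $D(e^{i\pi}\kappa)=D(\kappa)$ on a set with a limit point in $\Lambda$. The identity therefore holds throughout $\Lambda$, and so $D(\kappa_0)=D(\kappa_n)$ for every $n$.

For small $\lambda$ the operator $B$ of each obstacle is coercive, by Lemma \ref{fredholm} {\it (ii)}. Letting $n\to\infty$ and using Lemma \ref{decay}, we get $D(\kappa_0)=0$ for all small $\lambda$. Hence $D\equiv0$. Finally, for $\kappa>0$ the amplitudes are real analytic in $\omega$, and $\Omega$ is infinite.
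\end{proof}

\section{Logarithmic potentials and the Riemann map}

Let $c$ be the logarithmic capacity of $K$ and $\mu\in\X$ its equilibrium measure. We use \cite{R} for classical potential theory. By Frostman's theorem, $A(0)\mu$ is the constant $-(2\pi)^{-1}\log c$ in $\X'$. Also $J(0)\nu=(2\pi)^{-1}\langle\nu,1\rangle\,1$. Thus
\begin{equation}\label{Lmu}
L(\eta)\mu=\frac{\rho}{2\pi}\,1,\qquad \rho:=\eta-\log c .
\end{equation}
As in \cite{McG}, the logarithmic singularity is a perturbation of rank one.

\begin{lemma}\label{inverse}
\begin{itemize}
\item[{\it (i)}] For each $\varphi\in\X'$ there is exactly one pair $(\nu,t)\in\X\times\C$ with $\langle\nu,1\rangle=0$ and $A(0)\nu=\varphi-t$. It has $t=\langle\mu,\varphi\rangle$. The map $\Pi\varphi:=\nu$ is bounded and symmetric, and $\Pi1=0$.
\item[{\it (ii)}] For large real $\eta$,
\[
L(\eta)^{-1}\varphi=\Pi\varphi+\frac{2\pi}{\rho}\langle\mu,\varphi\rangle\,\mu .
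\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $(\nu,t)$ be a solution. Pairing with $\mu$ gives $t=\langle\mu,\varphi\rangle$. Since $J(0)\nu=0$, we must have $\nu=L(\eta)^{-1}(\varphi-t)$ for every large $\eta$. Conversely, this $\nu$ has total mass zero by (\ref{Lmu}) and symmetry, so it is a solution. Item {\it (ii)} now follows from (\ref{Lmu}), and it shows that $\Pi$ is bounded and symmetric.
\end{proof}

Write $z=x_1+ix_2$, and define
\[
\E(\varphi,\psi):=\langle\Pi\varphi,\psi\rangle,\qquad M(s):=\int e^{sz}\,d\mu\qquad(s\in\C).
\]

\medskip

\noindent{\em Continua.} If $K$ is a continuum, there is a conformal map of $\{|w|>1\}$ onto $Y$ of the form
\begin{equation}\label{Phi}
\Phi(w)=z_0+c\Big(w+\sum_{p\ge2}b_p\,w^{1-p}\Big).
\end{equation}
The set $-K$ corresponds to $-\Phi(-w)$, whose coefficients are $(-1)^pb_p$.

\begin{lemma}\label{conformal}
Let $K$ be a continuum and let $P,Q$ be polynomials in $z$. Write $P\circ\Phi=\sum_jP_jw^j$ and $Q\circ\Phi=\sum_jQ_jw^j$. Then
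\[
\langle\mu,P\rangle=P_0,\qquad
\E(P,Q)=4\pi\sum_{j\ge1}jP_jQ_{-j},\qquad
\E(P,\bar z)=4\pi c\,P_1 .
\]
\end{lemma}

\begin{proof}
Define $W$ to be zero on $K$, and define it on $Y$ by the finite sum
\[
W\circ\Phi=\sum_{j\ge1}P_j\,(w^j-\bar w^{-j}).
\]
Then $W$ is continuous. By conformal invariance its Dirichlet integral over bounded parts of $Y$ is finite. So $\chi W\in H^1_0(Y)$ for every $\chi\in C_0^\infty(\R^2)$.

The function $u:=P-W$ is harmonic in $Y$ and tends to $P_0$ at infinity. Hence $\nu:=-\Delta u\in\X$ has total mass zero, and $u=g_0*\nu+P_0$ by Liouville's theorem. Thus $A(0)\nu=P-P_0$. Lemma \ref{inverse} gives $\langle\mu,P\rangle=P_0$ and $\nu=\Pi P$.

If $\psi$ is harmonic in the whole plane, Green's formula gives
\[
\E(P,\psi)=\oint(\psi\,\dn W-W\,\dn\psi)\,ds,
\]
taken over the curve $\Phi(\{|w|=R\})$ with its outward normal. This integral is conformally invariant, so we evaluate it in the $w$-plane. The $j$-th term of $W$ pairs only with the part of $\psi\circ\Phi$ that has angular frequency $-j$. For $\psi=Q$ this part is $Q_{-j}w^{-j}$, and it contributes $4\pi jP_jQ_{-j}$. For $\psi=\bar z$ the only negative frequency is the term $c\bar w$, which contributes $4\pi cP_1$.
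\end{proof}

\noindent{\em A test for connectedness.} Let $U$ be a plane domain that contains $0$ and has a Green function, written $-\log|\xi|-\log c_U+o(1)$ near its pole at $0$. Let $B_U$ be the supremum of $|h(0)|^2$ over holomorphic functions $h$ of unit norm in $L^2(U)$. We use Suita's conjecture, now a theorem:
\begin{equation}\label{suita}
\pi B_U\ge c_U^2 .
\end{equation}
The inequality is due to B\l ocki \cite{Bl}. Guan and Zhou \cite{GZ} proved that equality holds if and only if $U$ is conformally equivalent to a disc with a relatively closed, possibly empty, polar set removed.

\begin{lemma}\label{connected}
$\E(z,\bar z)=4\pi c^2$ if and only if $K$ is equivalent to a continuum.
\end{lemma}

\begin{proof}
The ``if'' part follows from Lemma \ref{conformal}. For the converse, translate so that $0\in K$, and put $u:=g_0*\Pi z+\langle\mu,z\rangle$. Then $u=z$ in $\X'$, and $u$ is bounded at infinity with $\nabla u\in L^2$. By Plancherel's theorem,
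\[
\E(z,\bar z)=\langle-\Delta u,\bar u\rangle=\int|\nabla u|^2=4\int|\bar\partial u|^2 .
\]
Let $h\in L^2(Y)$ be holomorphic, so that $h=az^{-2}+O(z^{-3})$ at infinity. Since $u-z$ is locally in $H^1_0(Y)$, Stokes' formula gives
\[
\int_Yh\,\bar\partial u=\lim_{R\to\infty}\frac1{2i}\oint_{|z|=R}h\,(u-z)\,dz=-\pi a .
\]
Hence $4\pi^2|a|^2\le\|h\|^2\,\E(z,\bar z)$.

Let $U$ be the image of $Y\cup\{\infty\}$ under $\xi=1/z$. Then $c_U=c$, and $B_U$ is the supremum of $|a|^2/\|h\|^2$. It follows that $\E(z,\bar z)\ge4\pi^2B_U\ge4\pi c^2$. So the hypothesis forces equality in (\ref{suita}).

Consequently there is a conformal map $\Psi$ of $\{|w|>1\}\setminus N$ onto $Y$ that fixes $\infty$, where $N$ is bounded, relatively closed and polar. Being locally bounded, $\Psi$ extends holomorphically across $N$. The extension is injective. Otherwise two disjoint discs would have overlapping open images, and a point of the overlap outside the null set $\Psi(N)$ would have two preimages outside $N$. The complement of $\Psi(\{|w|>1\})$ is therefore a continuum, and it differs from $K$ by the polar set $\Psi(N)$.
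\end{proof}

\begin{lemma}\label{moments}
Two nonpolar compact sets with the same $c$ and the same $M$ are equivalent.
\end{lemma}

\begin{proof}
The Green function of $Y$ with pole at infinity is $\int\log|z-y|\,d\mu(y)-\log c$. Near infinity it is determined by $c$ and the Taylor coefficients of $M$. So the two Green functions agree on the unbounded component $O$ of $Y\cap Y'$.

At a point of $\partial O\cap Y$ the first Green function is positive. Such a point is therefore an irregular boundary point of $Y'$, and $\partial O\cap Y$ is polar by Kellogg's theorem. A relatively closed polar set does not disconnect $Y$, so $Y\setminus\partial O=O$. Thus $Y\setminus O$ is polar, and likewise $Y'\setminus O$.
\end{proof}

\section{Asymptotics of the forward amplitude}

Write $v=2re^{-i\theta}$ and $s=re^{i\theta}$, so that $e_v=e^{sz+\bar s\bar z}$. Then $\zeta=r^2$, $\eta=-\log r-\gamma$ and $\rho=-\log(cr)-\gamma$. Define the angular harmonics
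\[
F_k(r):=\frac1{2\pi}\int_0^{2\pi}F(2re^{-i\theta})\,e^{-ik\theta}\,d\theta ,
\]
and define coefficients $\alpha_k$, $\beta_k$ by
\begin{equation}\label{ab}
\E(e^{sz},e^{-sz})=\sum_{k\ge0}\alpha_ks^k,\qquad M(s)M(-s)=\sum_{k\ge0}\beta_ks^k .
\end{equation}
Both functions in (\ref{ab}) are even.

\begin{proposition}\label{expansion}
As $r\downarrow0$,
\begin{itemize}
\item[{\it (i)}] $F_k(r)=r^k\left\{\alpha_k+2\pi\beta_k/\rho+O(r^2|\log r|)\right\}$ for each $k\ge0$;
\item[{\it (ii)}] $F_0(r)=2\pi/\rho-2\,\E(z,\bar z)\,r^2+O(r^2/|\log r|)$.
\end{itemize}
In particular, $F$ determines $c$, $\E(z,\bar z)$ and all the $\alpha_k$ and $\beta_k$.
\end{proposition}

\begin{proof}
Abbreviate $V=V(2r)$ and $L=L(\eta)$. These operators do not depend on $\theta$. We have $V-L=O(r^2\eta)$, and $L^{-1}$ is bounded. Hence
\begin{equation}\label{neumann}
V^{-1}=L^{-1}-L^{-1}(V-L)L^{-1}+O(r^4\eta^2).
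\end{equation}
The monomial $z^a\bar z^b$ has norm at most $C^{a+b+1}$ in $\X'$. We may therefore expand $e_{\pm v}$ and integrate term by term. A term $s^a\bar s^{\,b}$ of $F$ contributes to $F_k$ only if $a-b=k$. So
\[
F_k(r)=r^k\sum_{a+a'=k}\frac{(-1)^{a'}}{a!\,a'!}\langle V^{-1}z^a,z^{a'}\rangle+O(r^{k+2}).
\]
Item {\it (i)} follows from (\ref{neumann}) and Lemma \ref{inverse} {\it (ii)}.

For $k=0$ we keep one more order:
\[
F_0(r)=\langle V^{-1}1,1\rangle+2r^2\left\{\langle V^{-1}1,|z|^2\rangle-\langle V^{-1}z,\bar z\rangle\right\}+O(r^4).
\]
Since $L^{-1}1=2\pi\mu/\rho$, formula (\ref{neumann}) gives $\langle V^{-1}1,1\rangle=2\pi/\rho+O(r^2/\rho)$. The expression in braces equals $-\E(z,\bar z)+O(1/\rho)$. This proves {\it (ii)}.

The constant $c$ is read off from $2\pi/F_0=\rho+o(1)$. The remaining quantities are then successive limits.
\end{proof}

\section{A phase retrieval lemma}

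Let $b=(b_p)_{p\ge2}$ be indeterminates, and give $b_p$ the weight $p$. Define formal series $m_j(s)$ by
\[
\exp\Big\{s\Big(w+\sum_{p\ge2}b_pw^{1-p}\Big)\Big\}=\sum_{j\in\mathbb{Z}}m_j(s)\,w^j .
\]
The coefficient of $s^n$ in $m_j$ is a polynomial in $b$ that is homogeneous of weight $n-j$. Define polynomials $\mathfrak a_k$, $\mathfrak b_k$, $\mathfrak d_k$, each homogeneous of weight $k$, by
\begin{align*}
\sum_k\mathfrak a_ks^k&=\sum_{j\ge1}j\,m_j(s)\,m_{-j}(-s),\\
\sum_k\mathfrak b_ks^k&=m_0(s)\,m_0(-s),\\
\sum_k\mathfrak d_ks^k&=m_1(s)\,m_{-1}(-s)+m_{-1}(s)\,m_1(-s).
\end{align*}
The sum over $j$ is finite at each order, because $m_j=O(s^j)$. For a continuum with Riemann map (\ref{Phi}), Lemma \ref{conformal} gives
\begin{equation}\label{dictionary}
\alpha_k=4\pi c^k\,\mathfrak a_k(b),\qquad \beta_k=c^k\,\mathfrak b_k(b),
\end{equation}
since the factors $e^{\pm sz_0}$ cancel.

\begin{lemma}\label{coefficients}
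Let $k\ge2$ be even.
\begin{itemize}
\item[{\it (i)}] The coefficient of $b_k$ is $2/(k-1)!$ in $\mathfrak b_k$, and $-2/(k-2)!$ in $\mathfrak d_k$.
\item[{\it (ii)}] If $k\ge4$, then
\[
\mathfrak a_k=\frac1{(k-2)!}\sum_{p+q=k}(-1)^{q+1}\binom{k-4}{q-2}b_pb_q+\text{terms of degree at least three}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Adopt the convention $1/n!=0$ for $n<0$. Modulo terms of degree at least three in $b$,
\[
m_j(s)=\frac{s^j}{j!}+\sum_p\frac{b_p\,s^{p+j}}{(p+j-1)!}+\frac12\sum_{p,q}\frac{b_pb_q\,s^{p+q+j}}{(p+q+j-2)!}.
\]
This gives {\it (i)}.

For {\it (ii)}, note that $m_{-j}$ has no term of degree zero when $j\ge1$. The term $s^j/j!$ of $m_j$, multiplied by the linear and quadratic parts of $m_{-j}(-s)$, produces the sums
\[
\sum_{j\ge1}\frac{(-1)^{k-j}}{(j-1)!\,(k-j-1)!}\qquad\text{and}\qquad
\sum_{j\ge1}\frac{(-1)^{k-j}}{(j-1)!\,(k-j-2)!}.
\]
They are multiples of $(1-1)^{k-2}$ and $(1-1)^{k-3}$, so both vanish.

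It remains to multiply the two linear parts. For an ordered pair $(p,q)$ with $p+q=k$, the coefficient of $b_pb_q$ is
\[
\sum_{j=1}^{q-1}\frac{j\,(-1)^{q-j}}{(p+j-1)!\,(q-j-1)!}
=\frac{-1}{(k-2)!}\sum_{n=0}^{q-2}(q-1-n)(-1)^n\binom{k-2}{n}.
\]
The last sum is the coefficient of $t^{q-2}$ in $(1-t)^{-2}(1-t)^{k-2}$. This equals $(-1)^q\binom{k-4}{q-2}$.
\end{proof}

For example,
\[
\mathfrak b_2=2b_2,\qquad \mathfrak b_4=\tfrac13b_4+\tfrac32b_2^2,\qquad
\mathfrak a_6=\tfrac1{12}\big(b_3^2-b_2b_4-2b_2^3\big).
\]
These three quantities determine $b_2$, $b_4$ and $b_3^2$. In general we need two features of {\it (ii)}: the variable $b_k$ is absent from $\mathfrak a_k$, and every product $b_pb_q$ of weight $k$ is present.

\begin{proposition}\label{retrieval}
Let $\mathfrak e$ denote either of the families $\mathfrak b$, $\mathfrak d$. Let $b$ and $b'$ be complex sequences such that $\mathfrak a_k(b)=\mathfrak a_k(b')$ and $\mathfrak e_k(b)=\mathfrak e_k(b')$ for every even $k\ge2$. Then either $b_p'=b_p$ for all $p$, or $b'_p=(-1)^pb_p$ for all $p$.
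\end{proposition}

\begin{proof}
A monomial of even weight has an even number of factors with odd index. The hypothesis is therefore unaffected if we replace $b'_p$ by $(-1)^pb'_p$.

Let $n$ be the least odd index with $(b_n,b'_n)\ne(0,0)$. If there is none, Lemma \ref{coefficients} {\it (i)} and induction give $b=b'$. Otherwise, discard all monomials that contain a variable with odd index below $n$, since they vanish on both sequences. In a remaining monomial of even weight $k$, every odd index is at most $k-n$. Moreover, the index $k-n$ occurs only in the monomial $b_nb_{k-n}$.

We prove the following statement by induction on even $k$:
\[
(\mathrm H_k)\qquad b_p=b'_p\quad\text{for all even }p\le k\text{ and all odd }p\le k-n .
\]
The statement $(\mathrm H_0)$ is empty. Assume $(\mathrm H_{k-2})$, and put $q:=k-n$. If $q<n$, there is nothing to prove for odd indices.

Suppose $q\ge n$, so that $k\ge6$. By Lemma \ref{coefficients} {\it (ii)}, $\mathfrak a_k$ does not contain $b_k$. All its monomials other than $b_nb_q$ therefore take the same value at $b$ and $b'$. The coefficient of $b_nb_q$ is a positive multiple of $\binom{k-4}{q-2}$, which is not zero. Hence
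\[
b_nb_q=b'_nb'_q .
\]
If $q=n$, this says $b_n'=\pm b_n\ne0$. After the replacement above, if necessary, we have $b'_n=b_n$. The replacement preserves $(\mathrm H_{k-2})$, because the odd entries covered by that statement are zero. If $q>n$, we divide by $b_n=b_n'\ne0$ and obtain $b_q=b'_q$.

In every case, all the variables in $\mathfrak e_k$ other than $b_k$ now agree. So $b_k=b'_k$ by Lemma \ref{coefficients} {\it (i)}, and $(\mathrm H_k)$ holds.
\end{proof}

\section{Recovery of the obstacle}

\begin{proposition}\label{core}
Let $K$ be a continuum and $K'$ a nonpolar compact set. If $F_K=F_{K'}$, then $K'\approx a+K$ or $K'\approx a-K$ for some $a$.
\end{proposition}

\begin{proof}
By Proposition \ref{expansion}, the two sets share $c$, $\E(z,\bar z)$ and all the $\alpha_k$, $\beta_k$. By Lemma \ref{connected}, $K'$ is equivalent to a continuum, and we may replace it by that continuum. Let $b$ and $b'$ be the coefficients of the two Riemann maps (\ref{Phi}). By (\ref{dictionary}), Proposition \ref{retrieval} applies with $\mathfrak e=\mathfrak b$. So the Riemann map of $K'$ differs by a constant from $\Phi(w)$ or from $-\Phi(-w)$.
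\end{proof}

\begin{proof}[Proof of Theorem \ref{soft}]
Combine Propositions \ref{recover} and \ref{core}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
By Propositions \ref{recover} and \ref{expansion}, the cross-section determines $c$ and $M(s)M(-s)$. The function $M$ is entire of exponential type, and $M(0)=1$. We argue with its zeros, as is usual in one-dimensional phase retrieval \cite{Ak}.

{\it (i)} All rotations of $K$ have the same cross-section on $I\times S^1$. So $M(s)M(-s)$ is invariant under rotations of $s$, and hence identically $1$. Thus $M$ has no zeros, and $M(s)=e^{as}$ for some $a$ by Hadamard's theorem. By Lemma \ref{moments}, $K$ is equivalent to the disc with centre $a$ and radius $c$.

{\it (ii)} The functions $M^\tau$ depend continuously on $\tau$, locally uniformly in $s$. Their zeros lie in the discrete zero set of $M^0(s)M^0(-s)$. By the argument principle, the multiplicity of each zero is independent of $\tau$. Hadamard's theorem gives $M^\tau(s)=e^{a(\tau)s}M^0(s)$. Now apply Lemma \ref{moments}.
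\end{proof}

\section{The sound-hard obstacle}

Let $K$ be bounded by a Lipschitz Jordan curve, with outward normal $\mathbf n$ and area $|K|$. A prime now denotes the derivative in anticlockwise arclength. The objects $c$, $\Pi$, $\E$ and $\alpha_k$ keep their earlier meaning. We use the standard properties of layer potentials \cite{McL}.

\medskip

\noindent{\em The forward amplitude.} We take as sources the double layers $\nu_\varphi$, defined for $\varphi\in H^{1/2}(\partial K)$ by $\langle\nu_\varphi,\psi\rangle=\langle\varphi,\dn\psi\rangle$. The hypersingular operator $W(\kappa)\varphi:=-\dn(g_\kappa*\nu_\varphi)$ satisfies Maue's formula
\begin{equation}\label{maue}
\langle W(\kappa)\varphi,\psi\rangle=\langle g_\kappa*\varphi',\psi'\rangle+\kappa^2\langle g_\kappa*(\varphi\mathbf n),\psi\mathbf n\rangle .
\end{equation}
It is coercive for $\kappa>0$, and $W(\kappa)-W(1)$ is compact. By (\ref{kernel}),
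\[
W(\kappa)=A_h(\zeta)-\eta J_h(\zeta),
\]
where $A_h$ and $J_h$ are entire, and $J_h$ is the kernel of $J$ paired with two double layers. Define the forward amplitude as in Section 2, with $-W$ in place of $V$. Thus
\[
F^h(v):=-\langle W(|v|)^{-1}\dn e_v,\dn e_{-v}\rangle .
\]
Formulae (\ref{sheets}) and (\ref{J}) persist. So does Lemma \ref{optical}, except on the discrete set where $\lambda^2$ is a Neumann eigenvalue of the interior.

For small $\lambda>0$ the operator $J_h$ is injective. Indeed, a double layer potential with zero far field vanishes in $Y$. Inside $K$ it then solves the homogeneous Neumann problem, so it vanishes there too. Its jump $\varphi$ is therefore zero.

We claim that $\mathrm{Re}\,W(\kappa_0)+tJ_h$ is coercive for large $t$. If not, there are $t_n\to\infty$ and unit vectors $\varphi_n$ on which these forms are at most $1/n$. Then $\langle J_h\varphi_n,\bar\varphi_n\rangle\to0$, so $\varphi_n\to0$ weakly. This is impossible, since $\mathrm{Re}\,W(\kappa_0)$ is a compact perturbation of a coercive operator.

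Thus Lemma \ref{decay} applies with $\epsilon=-1$. The proof of Proposition \ref{recover} now shows that equal cross-sections give equal forward amplitudes, whichever boundary conditions the two obstacles carry.

\medskip

\noindent{\em Low energy.} The logarithm enters one order later than in the sound-soft case.

\begin{proposition}\label{hardexp}
As $r\downarrow0$, the angular harmonics of $F^h$ satisfy
\begin{itemize}
\item[{\it (i)}] $F^h_k(r)=r^k\left\{\alpha_k-8\pi c^{k+2}\,\mathfrak d_k(b)\,r^2\eta+O(r^2)\right\}$ for even $k\ge2$;
\item[{\it (ii)}] $F^h_0(r)=(8\pi c^2-4|K|)\,r^2-\pi^{-1}\big(8|K|^2+16\pi^2c^4+|\alpha_2|^2\big)\,r^4\eta+O(r^4)$.
\end{itemize}
\end{proposition}

\begin{proof}
For $l\in\mathbb{Z}$ let $U_l:=|l|!\,r^{-|l|}I_{|l|}(2r|z|)\,e^{il\arg z}$, where $I_l$ is the modified Bessel function. Each $U_l$ is entire in $\zeta=r^2$ and solves $\Delta U_l=4\zeta U_l$. At $\zeta=0$ it equals $z^l$ for $l\ge0$, and $\bar z^{|l|}$ for $l<0$. The Jacobi--Anger and Graf formulae give
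\[
e_v=\sum_l\frac{r^{|l|}e^{il\theta}}{|l|!}\,U_l,\qquad
\langle J_h\varphi,\psi\rangle=\frac1{2\pi}\sum_l\frac{(-1)^l\zeta^{|l|}}{(|l|!)^2}\langle\varphi,\dn U_l\rangle\langle\psi,\dn U_{-l}\rangle .
\]

Split $H^{1/2}(\partial K)$ into the constants and the space $H_0$ of functions with mean zero. Let $Z$ multiply the constant component by $1/r$ and act as the identity on $H_0$. We use the same letter for its transpose.

By (\ref{maue}), $\langle A_h(0)\varphi,\psi\rangle=\langle g_0*\varphi',\psi'\rangle$. This form is coercive on $H_0$ by Lemma \ref{fredholm} {\it (ii)}. Also $A_h(\zeta)1=O(\zeta)$. Since $\mathbf n\,ds=-\nabla1_K$, we have $\langle g_0*\mathbf n,\mathbf n\rangle=|K|$. Therefore
\[
ZA_hZ=\mathrm{diag}\big(4|K|,\,A_h(0)|_{H_0}\big)+O(r),\qquad
Z\dn U_l=\Big(4r\int_KU_l,\ \dn U_l|_{H_0}\Big).
\]
Thus $Z\dn U_l=O(C^{|l|})$ and $Z\dn U_0=O(r)$. It follows that $ZJ_hZ=O(r^2)$.

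Put $Q(\varphi,\psi):=\langle A_h(\zeta)^{-1}\dn\varphi,\dn\psi\rangle$. Each $Q(U_l,U_n)$ is meromorphic in $\zeta$ and bounded as $\zeta\downarrow0$, so it is holomorphic at $0$. The last display yields
\[
Q(U_0,U_0)=4|K|\zeta+O(\zeta^2),\qquad Q(U_0,U_n)=O(\zeta).
\]

Next we find the limit $Q_0$ of $Q$ at $\zeta=0$. Let $P^*$ be the harmonic conjugate of a harmonic polynomial $P$, so that $\dn P=(P^*)'$. The equation $A_h(0)\varphi=\dn P$ says that $g_0*\varphi'+P^*$ is constant on $\partial K$, and hence on $K$. Lemma \ref{inverse} gives $\varphi'=-\Pi P^*$. Consequently
\[
Q_0(P_1,P_2)=\E(P_1^*,P_2^*).
\]
Since $P^*=-iP$ for holomorphic $P$, and $P^*=iP$ for antiholomorphic $P$, we get $Q_0=-\E$ on two polynomials of the same kind and $Q_0=\E$ on two of opposite kinds.

The Neumann series for $(ZWZ)^{-1}$ now gives
\[
F^h(v)=-Q(e_v,e_{-v})-\frac{\eta}{2\pi}\sum_l\frac{(-1)^l\zeta^{|l|}}{(|l|!)^2}\,Q(e_v,U_l)\,Q(U_{-l},e_{-v})+\mathscr{R}.
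\]
The remainder $\mathscr{R}$ is the pairing of $Z\dn e_v$ with $Z\dn e_{-v}$ through an operator that is $O(r^4\eta^2)$ and independent of $\theta$. Its $k$-th harmonic is $O(r^{4+\max(k,2)}\eta^2)$.

Let $k\ge2$. The first term contributes $\alpha_kr^k+O(r^{k+2})$ to $F^h_k$. In the sum, the terms with $l\ne\pm1$ contribute $O(r^{k+4}\eta)$. Up to the same error, the terms $l=\pm1$ contribute $r^{k+2}\eta$ times the coefficient of $s^k$ in
\[
-\frac1{2\pi}\left\{\E(e^{sz},z)\,\E(\bar z,e^{-sz})+\E(e^{sz},\bar z)\,\E(z,e^{-sz})\right\}.
\]
By Lemma \ref{conformal}, $\E(e^{sz},z)=4\pi c\,e^{sz_0}m_{-1}(cs)$ and $\E(e^{sz},\bar z)=4\pi c\,e^{sz_0}m_1(cs)$. This proves {\it (i)}.

Let $k=0$. The first term contributes $-4|K|r^2+2\,\E(z,\bar z)r^2+O(r^4)$. Up to $O(r^6\eta)$, the term $l=0$ contributes $-(8/\pi)|K|^2r^4\eta$, and the terms $l=\pm1$ together contribute
\[
-\pi^{-1}\big(|\E(z,z)|^2+\E(z,\bar z)^2\big)\,r^4\eta .
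\]
Since $\E(z,\bar z)=4\pi c^2$ and $\E(z,z)=-\alpha_2$, we obtain {\it (ii)}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hard}]
The two forward amplitudes agree. The zeroth harmonic is asymptotic to $2\pi/\rho$ for a sound-soft obstacle, and is $O(r^2)$ for a sound-hard one. So the boundary conditions coincide. In the sound-soft case we apply Proposition \ref{core}, noting that equivalent Lipschitz sets of this kind are equal.

In the sound-hard case, Proposition \ref{hardexp} shows that the obstacles share all the $\alpha_k$ and the two numbers $2\pi c^2-|K|$ and $|K|^2+2\pi^2c^4$. When the first number is fixed, $|K|$ increases with $c$, so the second number is strictly increasing in $c$. The capacities are therefore equal. Proposition \ref{hardexp} {\it (i)} and (\ref{dictionary}) then show that all the $\mathfrak a_k$ and $\mathfrak d_k$ agree. Apply Proposition \ref{retrieval} with $\mathfrak e=\mathfrak d$.
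\end{proof}

\section{Growth of the Wiener sausage}

Let $S_v(t)$ denote the expected area that appears in the definition of $G_K(v)$. Filling the holes of $K$ changes $S_v(t)$ by at most their area, because a path that enters the filled set without meeting $K$ must start in a hole. So we may continue to assume that $K$ has connected complement.

\begin{proposition}\label{growth}
The limit $G_K(v)$ exists, and $G_K(v)=F_K(v)$ for $v\ne0$.
\end{proposition}

\begin{proof}
The function $S_v$ is finite, non-decreasing and subadditive, so the limit exists. Let $\mathbb{P}^v_y$ be the law of the diffusion with generator $\Delta+2v\cdot\nabla$ started at $y$. Let $\tau_K$ be the hitting time of $K$. By Fubini's theorem,
\[
S_{-v}(t)=\int_{\R^2}\mathbb{P}^v_y(\tau_K\le t)\,dy .
\]
Let $p>0$ and $\kappa:=(p+|v|^2)^{1/2}$. The Cameron--Martin formula gives
\[
\mathbb{E}^v_y\big[e^{-p\tau_K}\big]=e^{-v\cdot y}\,\mathbb{E}_y\big[e^{-\kappa^2\tau_K}e_v(X_{\tau_K})\big].
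\]
Give $H^1(\R^2)$ the inner product $\int\nabla u\cdot\nabla\bar u'+\kappa^2u\bar u'$. As a function of $y$, the last expectation is the orthogonal projection of a cut-off of $e_v$ onto the orthogonal complement of $H^1_0(Y)$ (\cite{FOT} Theorem 4.3.1). That is, it equals $g_\kappa*\nu$ with $\nu=V(\kappa)^{-1}e_v$.

Since $\kappa>|v|$, we have $g_\kappa*e_{-v}=e_{-v}/p$. Integrating in $y$ therefore gives
\[
p^2\int_0^\infty e^{-pt}S_{-v}(t)\,dt=\langle V(\kappa)^{-1}e_v,e_{-v}\rangle .
\]
Let $p\downarrow0$. The left side tends to $G_K(-v)$, and the right side tends to $F_K(v)=F_K(-v)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sausage}]
Conditioned on its endpoint, Brownian motion with drift is a Brownian bridge. Hence
\[
S_v(t)=\int_{\R^2}(4\pi t)^{-1}e^{-|x-2tv|^2/4t}\,\gamma_K(t,x)\,dx ,
\]
and {\it (ii)} implies {\it (i)}. Under {\it (i)}, Proposition \ref{growth} and analyticity give $F_K=F_{K'}$ on $\R^2\setminus\{0\}$. The result follows from Proposition \ref{core}.
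\end{proof}

\end{document}
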